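\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\m}{\mathbf m}

\begin{document}

\title[Malnormal free subgroups of hyperbolic groups]{Malnormal free subgroups of hyperbolic groups with unsolvable membership problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct a $C'(1/6)$ small cancellation group with a finitely generated free subgroup which is malnormal and has unsolvable membership problem. Thus a free subgroup of a hyperbolic group can have non-recursive distortion, even under the strongest form of the finite height condition in Swarup's question on quasiconvexity. We also obtain a group with a finite two-dimensional classifying space, no Baumslag-Solitar subgroups and unsolvable word problem.
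\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with how far the position of a subgroup among its conjugates controls its geometry. In a word hyperbolic group, quasiconvexity is equivalent to Bowditch's dynamical quasiconvexity \cite{Bow}. From the dynamical condition, Yang \cite{Ya} derived a limit set intersection theorem, together with the facts that an infinite quasiconvex subgroup has finite index in its commensurator and is not conjugate to a proper subgroup of itself. Gitik-Mitra-Rips-Sageev \cite{GMRS} proved that a quasiconvex subgroup has finite height. The strongest condition of this type is that $H<G$ be \textit{malnormal}, that is, $H\cap gHg^{-1}=1$ for all $g\notin H$.

Swarup asked whether a finitely presented subgroup of finite height in a hyperbolic group must be quasiconvex \cite[Q 1.8]{Be}. For malnormal subgroups of virtually special groups, see \cite[Question 1.2]{Tr}. Positive answers were given by Mitra \cite{Mi} for certain edge groups of splittings, and by Tran \cite{Tr} for malnormal subgroups of one-ended right-angled Coxeter groups. Finite generation cannot be omitted \cite{DM}.

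Short of quasiconvexity, one may hope that malnormality gives some effective bound on distortion. Rips \cite{Ri} found finitely generated subgroups of hyperbolic groups with unsolvable membership problem, but these are normal and not finitely presented. For free subgroups, the largest distortion we know of in the literature is the Ackermannian distortion of Brady-Dison-Riley \cite{BDR}. See Dani-Riley \cite{DR} for further examples and a discussion of their height. Our main result shows that there is no recursive bound for free subgroups, even malnormal ones.

\begin{thm}\label{thm:main}
Let $S\subset\mathbb N$ be recursively enumerable. There exist a finitely presented torsion-free $C'(1/6)$ group $G$, a finitely generated free malnormal subgroup $H<G$, and a computable sequence of words $h_\nu$ such that
\[
h_\nu\in H\iff \nu\in S.
\]
\end{thm}

\begin{cor}\label{cor:distortion}
There is a virtually special hyperbolic group with a finitely generated free malnormal subgroup whose membership problem is unsolvable. The distortion of this subgroup is not bounded by any recursive function. In particular, it is not quasiconvex.
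\end{cor}

Mitra \cite{Mi} pointed out that doubling along a non-quasiconvex malnormal subgroup bears on the question whether groups without Baumslag-Solitar subgroups are hyperbolic \cite[Q 1.1]{Be}. Italiano-Martelli-Migliorini \cite{IMM} answered that question negatively. Their examples lie in hyperbolic groups, and so have solvable word problem. We obtain the following.

\begin{cor}\label{cor:double}
There is a group with a finite two-dimensional classifying space which contains no Baumslag-Solitar subgroup and has unsolvable word problem.
\end{cor}

The subgroup $H$ is the fundamental group of an infinite tower of finite graphs which collapses to its lowest level. The edge labels encode a linear action on a torus, and this makes $H$ malnormal. The tower also runs a counter machine. When the machine halts, two long vertical paths are folded together, so that two vertices far below become equal.

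\begin{rem}
Lemma \ref{lem:tau} adapts the canonical completion of Haglund-Wise \cite{HW}, in the form given by Shepherd \cite{Sh}. The digit-by-digit description of affine maps in Section 4 is that of Brunner-Sidki \cite{BS}. The way the tower reproduces its own structure is in the spirit of the fixed-point tilings of \cite{DRS}.
\end{rem}

The paper is organized as follows. Section 2 contains a criterion for malnormality and a representation of right-angled Coxeter groups. In Section 3, we construct a finite complex, the skeleton, and in Section 4 we build the tower over it. Section 5 studies pairs of paths with the same label. The final section proves the results stated above.

\section{Preliminary results}

We write $\|\cdot\|$ for the largest absolute value of an entry of a matrix. We use Greendlinger's lemma \cite[Chapter V]{LS}: in a reduced disc diagram over a $C'(\lambda)$ presentation, $\lambda\le1/6$, with nonempty cyclically reduced boundary label, some cell meets the boundary in an arc longer than $1-3\lambda$ times its perimeter.

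\begin{lem}\label{lem:sc}
Let $G$ have a finite presentation whose relators are cyclically reduced, have length $L$, are not proper powers, and have all pieces shorter than $L/40$. Let $Y$ be a connected $2$-complex whose edges are labelled by generators and whose cells read relators. Suppose that
\begin{enumerate}
\item[(a)] the edges leaving a vertex have distinct labels;
\item[(b)] every path reading at least $L/40$ consecutive letters of a cyclic relator, or of its inverse, extends to the boundary of a cell reading that relator.
\end{enumerate}
Then a path whose label is trivial in $G$ is closed and null-homotopic. In particular, $\pi_1Y$ embeds as a subgroup $H<G$. Moreover, $H$ is malnormal if
\begin{enumerate}
\item[(c)] essential closed paths with the same label have the same initial vertex.
\end{enumerate}
\end{lem}

\begin{proof}
By (a) and (b), each step of Dehn's algorithm is a homotopy in $Y$. This proves the first assertion. Hence the $1$-skeleton of $\widetilde Y$ embeds in the Cayley graph, with image $Y_1$ say.

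Let $1\ne h\in H\cap gHg^{-1}$, and note that $G$ is torsion-free. Let $\sigma$ be a shortest path from $Y_1$ to $Y_2=gY_1$. For large $j$, choose paths $\alpha\subset Y_1$, $\beta\subset Y_2$ and a disc diagram with boundary $\alpha(h^j\sigma)\beta^{-1}\sigma^{-1}$, minimizing first the area and then the perimeter. The paths $\alpha,\beta$ are reduced and longer than $L$. No cell meets either of them in $L/40$ consecutive edges, since by (b) we could push the path across it.

If $\sigma$ is nontrivial, its minimality makes the boundary cyclically reduced. Greendlinger's lemma then puts more than half of a cell on $\sigma$ or $h^j\sigma$, which is absurd. So $\sigma$ is a vertex $a$. Removing the common initial and terminal segments of $\alpha,\beta$ and applying the lemma again gives $\alpha=\beta$. This path projects to essential closed paths in $Y$ with the same label, based at $Ha$ and $Hg^{-1}a$. By (c), $g\in H$.
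\end{proof}

The next statement combines Agol's theorem \cite{Ag}, the malnormal special quotient theorem \cite{Wi2,AGM}, and the Dehn filling theorem \cite{Os,GM}.

\begin{thm}\label{thm:msqt}
Let $G_0$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. Let $\{S_i\}$ be a finite malnormal family of quasiconvex subgroups, and let $F\subset G_0\setminus\{1\}$ be finite. Then there are finite index normal subgroups $N_i\lhd S_i$ whose normal closure $\mathcal N$ misses $F$ and has $G_0/\mathcal N$ residually finite.
\end{thm}

Let $R$ be a right-angled Coxeter group with $d\ge16$ standard generators, none of them central. Put
\[
m=30d^2,\qquad N=md,\qquad D=3N^2,\qquad \zeta_i=2^{4^id}\quad(1\le i\le m).
\]
Define $\rho_i\colon R\to GL_d(\Z)$ by letting a generator $W$ change only the $W$-coordinate, by the rule
\[
v_W\mapsto -v_W+\zeta_i\sum v_{W'},
\]
where $W'$ ranges over the generators not commuting with $W$. Let $\rho=\bigoplus\rho_i$ and $T_W=\rho(W)$. Then $T_W\equiv I$ modulo $2$, and left multiplication by $T_W$ changes only the rows with indices $(i,W)$.

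\begin{lem}\label{lem:rho}
There is a constant $C$, depending only on $R$, with the following properties.
\begin{enumerate}
\item The representation $\rho$ is faithful, and $|g|\le C\log(2\|\rho(g)\|)$.
\item If $\rho(g)^{\otimes3}$ lies in the span of $D$ integer matrices of norm at most $E\ge2$, then $|g|\le C\log E$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply a reduced word for $g\neq1$ to $(1,\dots,1)$, one letter at a time. When $W$ is applied, let $\mu$ be the largest $v_{W'}$ in the sum above. We claim that $\mu\ge v_W$, so that the new $v_W$ lies between $(\zeta_i-1)\mu$ and $d\zeta_i\mu$. This is clear at the first occurrence of $W$. At a later one, some $W'$ in the sum has been applied since the previous occurrence, and by induction this made $v_{W'}\ge v_W$.

Thus $(\zeta_i-1)^{h_W}\le v_W\le(d\zeta_i)^{h_W}$, where the integers $h_W$ start at $0$ and obey $h_W\mapsto1+\max h_{W'}$. By the same argument each letter increases one of them, so $h=\max h_W\ge|g|/d$. The sum $\phi_i$ of the entries of $\rho_i(g)$ satisfies
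\[
(\zeta_i-1)^h\le\phi_i\le d(d\zeta_i)^h.
\]
This proves (1). It also shows that any two of the products $\phi_i\phi_j\phi_k$, $i<j<k$, differ by a factor of at least $2^h$.

These products are sums of entries of diagonal blocks of $\rho(g)^{\otimes3}$. Since $\binom m3>D$, the block sums satisfy a nontrivial integer relation on the given span. By Cramer's rule, we may take its coefficients at most $(C'E)^D$, where $C'$ depends only on $R$. Comparing the largest term with the others gives $2^h\le m^3(C'E)^D$, and (2) follows.
\end{proof}

\section{The skeleton}

\subsection{A presentation}
We use twelve symbols $\circ,p,g_1,\dots,g_{10}$, called \textit{kinds}. A \textit{move} $\mu$ assigns to each kind $\kappa$ a permutation $\pi_\kappa$ of $\{0,1\}$ and, for $s,\beta\in\{0,1\}$, a word $\omega(\kappa,s,\beta)$ of length at most $3$ in $p^{\pm1},g_i^{\pm1}$. There are finitely many moves.

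Fix distinct primes $q_1,\dots,q_5>10^4$, and put $L=10q_1\cdots q_5$ and $\Pi=L/\min q_b$. In an $L$-gon, put side number $5i+b$, where $1\le b\le5$, in the \textit{class} $(b,i\bmod q_b)$. The classes with first index $b$ form the $b$th \textit{block}. Let $J$ be the set of classes.

Going round the polygon and changing the coordinate indexed by the class of each side, we obtain a closed path in the cube $[0,1]^J$. The coordinates of the $b$th block determine, modulo $2q_b$, how many sides of that block have been traversed. By the Chinese remainder theorem the path is embedded. Furthermore,
\begin{equation}\label{eq:rot}
\text{rotation by $L/q_b\le\Pi$ sides preserves all coordinates outside block $b$.}
\end{equation}

Take a large number of \textit{horizontal} letters, equally many of each kind. For each move $\mu$ and each $s\in\{0,1\}$, take a \textit{chain} $t_1,t_2,\dots$ of \textit{vertical} letters, thought of as pointing down. The relators, each written on our polygon, are as follows.
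\begin{enumerate}
\item[(i)] For each horizontal letter $e$, of kind $\kappa$ say, and all $\mu,s,\beta$, there is a relator $t^{-1}et'=f$. Here $t$ is in the chain $(\mu,s)$ and $t'$ is in the chain $(\mu,\pi_\kappa s)$. Only the letters $t_6,t_{12},\dots$ are used for this purpose, each at most once, and the chains are just long enough. Put $\omega=\omega(\kappa,s,\beta)$.
\item[(ii)] For consecutive letters of a chain there is a relator $t_i^{-1}t_{i+1}=f$. Put $\omega=1$.
\end{enumerate}
Each $f$ is a word in horizontal letters, called the \textit{floor}. A \textit{window} is a subpath of a floor of length at least $L/100$. Reading the kinds along a floor, with $\circ$ read as $1$, defines a walk in the Cayley tree of the free group on $p,g_1,\dots,g_{10}$. Let $\mathcal T$ be the subtree spanned by $1,g_1,\omega,\omega g_1$.

\begin{lem}\label{lem:floors}
The floors can be chosen with the following properties.
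\begin{enumerate}
\item The walk goes from $1$ to $\omega$ inside $\mathcal T$, and letters of kind $p$ occur only on sides in the class of $e$.
\item In every window, the walk stays at each vertex of $\mathcal T$ for $\Pi$ consecutive sides.
\item The letters of each relator are distinct. Joining two letters each time they are adjacent in a relator gives a simple graph of girth at least $6$.
\end{enumerate}
\end{lem}

\begin{proof}
Let the walk make repeated tours of $\mathcal T$, of at most ten steps each, and finally go to $\omega$. Take every step on a side of one fixed class, that of $e$ in case (i), after waiting between $\Pi$ and $2\Pi$ sides. A window has at least $100\Pi$ sides, so this gives (1) and (2).

It remains to choose letters of the prescribed kinds. The adjacencies outside the floors already satisfy (3). The total length of the floors is bounded by a constant times the number of letters of each kind. So there is a constant $C$ such that, at any stage, half the letters of each kind have been used fewer than $C$ times. Using only these letters keeps the degree of the graph bounded.

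If there are enough letters, we can therefore choose those of each new floor at distance at least $6$, in the existing graph, from each other and from the rest of their relator. This creates no cycle of length less than $6$.
\end{proof}

Let $X$ be the presentation complex. Its pieces have length one, so $\pi_1X$ is hyperbolic. The \textit{height} homomorphism $\pi_1X\to\Z$ sends vertical letters to $-1$ and horizontal letters to $0$.

\subsection{Covers}
For a subcomplex $Z$ of a cover of $X$, let $Z^\square$ be obtained by replacing each cell by a copy of $[0,1]^J$, attached along the embedded path above. By a \textit{cube} we mean one of these copies. The complex $Z^\square$ is homotopy equivalent to $Z$, and is nonpositively curved by Lemma \ref{lem:floors}(3). Its hyperplanes are called \textit{walls}.

\begin{lem}\label{lem:cover}
There is a finite cover $Z$ of $X$ such that the following hold in $Z^\square$.
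\begin{enumerate}
\item[(Z1)] Cubes are embedded, and distinct edges at a vertex have distinct walls.
\item[(Z2)] Two edges at a vertex whose walls cross span a square.
\item[(Z3)] Distinct cubes have at most one wall in common.
\item[(Z4)] Three pairwise crossing walls pass through a common cube.
\end{enumerate}
\end{lem}

\begin{proof}
These properties hold in the CAT(0) cube complex $\widetilde X^\square$. For (Z3), note that two hyperplanes have connected intersection and that no square lies in two cubes.

Cut each cell of $X$ into quadrilaterals by spokes from its center to the midpoints of its sides. Give each quadrilateral a symmetric hyperbolic metric, with angle $\pi/3$ at the vertex of $X$ and three right angles. Then $\widetilde X$ is CAT($-1$). The spokes ending on the edges of a wall form a convex tree, and distinct trees share no segment. Hence the wall stabilizers are quasiconvex and form a malnormal family.

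Apply Theorem \ref{thm:msqt} to this family, with $F$ so large that the images of the trees in $\widetilde X/\mathcal N$ have girth greater than $240$. Cone off these finite graphs. The resulting complex $\mathcal C$ is locally finite and simply connected. Give each cone triangle the angles $\pi/2$ at the midpoint, $\pi/3$ at the center and $\pi/12$ at the apex. Every cycle in a link then has length at least $2\pi$, and every face has angle defect at least $\pi/12$.

By the Gauss-Bonnet formula, a closed path of length at most $20$ bounds a reduced diagram with at most $240$ faces. Such a diagram has no apex in its interior. It therefore lifts to the complex obtained by coning off the trees in $\widetilde X$. At an apex which is a cut point, we match the lifts using $\mathcal N$.

By residual finiteness, $\pi_1X/\mathcal N$ has a finite index subgroup moving every vertex of $\mathcal C$ by more than $20$. Let $Z$ be the corresponding cover of $X$. A failure of one of (Z1)--(Z4) is a closed chain of at most three cubes, three walls and one vertex. It gives a closed path of length at most $20$ in the coned-off $Z$. This path has a closed lift, which would be a failure of the same property in $\widetilde X^\square$.
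\end{proof}

\begin{lem}\label{lem:tau}
There is a constant $C$ such that, for every $\tau$, the complex $Z$ has a connected cover $Z_\tau$ of degree at most $C\tau^C$ which satisfies \textup{(Z1)--(Z3)} and whose loops have height divisible by $\tau$.
\end{lem}

\begin{proof}
Let $R_Z$ be the right-angled Coxeter group on the walls of $Z$, with crossing walls commuting. Let $V$ be the vertex set of the $\Z/\tau$-cover of $Z^\square$ defined by height. Let a wall move a vertex along the edge dual to that wall if there is one, and fix it otherwise. By (Z1) and (Z2), this is an action of $R_Z$ on $V$. It commutes with $\Z/\tau$.

Compose this action with the retraction onto each standard subgroup of $R_Z$, and let $P$ be the image of $R_Z$ in the product of all these permutation groups. Then $|P|\le C\tau^C$. The retractions descend to $P$, so the images of standard subgroups satisfy $P_I\cap P_{I'}=P_{I\cap I'}$. Let $Z_\tau$ correspond to the kernel of $\pi_1Z\to R_Z\to P$. Its loops have height divisible by $\tau$, and it inherits (Z1) and (Z2).

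Suppose that two cubes of $Z_\tau^\square$ share two walls. They lie over the same cube $c$ of $Z^\square$. Choose vertices of them over one vertex $v$ of $c$. These are joined by a path along each of the two walls, and both paths define the same element $\gamma\in P$. By (Z4) and (Z3), $\gamma$ lies in the subgroup generated by the walls of $c$. This subgroup acts freely on the vertices of $c$, while $\gamma$ fixes $v$. Hence $\gamma=1$ and the two cubes coincide.
\end{proof}

By the polynomial bound, we can fix $\tau$ so that the walls of $Z_\tau$ have distinct \textit{addresses} in $\{2,\dots,2^\tau-1\}$. Let $\Theta_j$, for $j\in\Z/\tau$, be the graph of horizontal edges at height $j$. For an edge of $\Theta_j$ with wall $W$, let $\beta_j(W)$ be the $j$th binary digit of the address of $W$, where $0\le j<\tau$. Among the cells of type (i) having this edge in the role of $e$, delete those with $\beta\ne\beta_j(W)$. The remaining complex $\X$ is the \textit{skeleton}.

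Let $R$ be the right-angled Coxeter group on the walls of $Z_\tau$, in which two walls commute when they pass through a cube of $\X^\square$. Add free factors of order two if necessary, so that Lemma \ref{lem:rho} applies. For a path $\gamma$ crossing $W_1,\dots,W_h$, write $\rho(\gamma)=T_{W_h}\cdots T_{W_1}$, and let $|\gamma|$ be the length of $W_1\cdots W_h$ in $R$.

\begin{prop}\label{prop:skeleton}
\begin{enumerate}
\item The group $\pi_1\X$ is torsion-free, and a loop $\gamma$ is null-homotopic if and only if $\rho(\gamma)=I$.
\item The complex $\X$ is a graph of spaces with $\pi_1$-injective attaching maps, whose vertex spaces are the components of the $\Theta_j$.
\item A simple closed path lying over a single horizontal letter generates its own centralizer in $\pi_1\X$.
\end{enumerate}
\end{prop}

\begin{proof}
By (Z2) and (Z3), two edges of $\X^\square$ at a vertex whose walls commute span a square in a cube which has not been deleted. Together with (Z1), this says that the map from the universal cover of $\X^\square$ to the Davis complex of $R$ is a local isometry. It is therefore injective, which gives (1).

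For each move and each $j$, form the graph with a vertex for each vertical edge and an edge for each cell between $\Theta_{j+1}$ and $\Theta_j$. Collapsing the chains turns it into a double cover of $\Theta_{j+1}$. Its map to $\Theta_j$ along the floors is an immersion, by Lemma \ref{lem:floors}(3). This gives (2).

For (3), apply Lemma \ref{lem:sc} to the given circle and the presentation whose generators and relators are the edges and cells of $\X$. Condition (b) is vacuous, since no relator repeats a letter of $X$.
\end{proof}

\section{The tower}

\subsection{Levels and layers}
Let $P_n$ be the set of $N\times N$ matrices over $\Z/2^n$ congruent to $I$ modulo $2$. A \textit{level} consists of an index $j\in\Z/\tau$, a base vertex $\theta^*\in\Theta_j$, a \textit{size} $n$, and a finite set $U$ with permutations $g_1,\dots,g_{10}$ and $p_W$, one for each wall $W$. These permutations act on the right and are called \textit{registers}.

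We regard a level as a covering graph of $\Theta_j$, with vertices $(\theta,x,\upsilon)$, where $x\in P_n$ and $\upsilon\in U$. An edge from $\theta$ to $\theta'$ with wall $W$ lifts to edges
\[
(\theta,x,\upsilon)\to(\theta',T_Wx,\upsilon a),
\]
where $a$ is $1$, $p_W$ or $g_i$ according to its kind. We call $x$ the \textit{position}.

Given a level and a move $\mu$, let $t^*$ be the edge ending at $\theta^*$ over the first letter of the chain $(\mu,0)$, and put $T^*=\rho(t^*)$. Form a covering graph $\Gamma^+$ of $\Theta_{j+1}$ with vertices $(\theta,x,\upsilon,s)$, where $s\in\{0,1\}$ is a new \textit{bit}. An edge of kind $\kappa$ with wall $W$ lifts to
\[
(\theta,x,\upsilon,s)\to\bigl(\theta',\,T_Wx,\,\upsilon\,\omega(\kappa,s,\beta_{j+1}(W)),\,\pi_\kappa s\bigr),
\]
with $p$ read as $p_W$. A vertical edge of the chain $(\mu,s)$ with wall $W$ lifts to
\[
(\theta,x,\upsilon,s)\to(\theta',T_WxT^*,\upsilon).
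\]
By Lemma \ref{lem:floors}(1), the cells of the move lift as well. The next level will be a union of components of $\Gamma^+$, called a \textit{restriction}. Its base vertex is the initial vertex of $t^*$. The vertical edges and cells below it form a \textit{layer}.

Every level will carry a coloring $\operatorname{col}$ of $P_n\times U$. The \textit{datum} of a vertex of $\Gamma^+$ is
\[
\bigl(s,\ \operatorname{col}(xT^*,\upsilon),\ \operatorname{col}(xT^*,\upsilon g_1)\bigr).
\]
We say that the vertex \textit{inherits} the middle entry. We shall observe three rules.
\begin{enumerate}
\item[(R1)] There are finitely many colors in all, and the color of any vertex determines the next move.
\item[(R2)] The datum determines, independently of the level, whether the vertex is retained and what its color is.
\item[(R3)] A color is a tuple of functions, each depending on $\upsilon$ and on at most four rows of $x$. The indices of these rows are constant on a level and are determined by the color.
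\end{enumerate}

\subsection{Programs}
Let $a_0,\dots,a_{A-1}$ be permutations of $U$, with $A$ a power of two. A level \textit{holds} this list if its set is $U\times\Z/A$, the register $g_1$ adds one to the second coordinate, $g_2$ acts as $a_i$ on the \textit{sheet} $U\times\{i\}$, and all other registers are trivial. Then $g_1^ig_2g_1^{-i}$ acts on sheet $0$ as $a_i$.

\begin{lem}\label{lem:hold}
Suppose that a level holds generators of a group $\A$ acting on $U$. Take a list in the iterated wreath product $\A\wr\Z/2\wr\dots\wr\Z/2$, acting on $U\times\{0,1\}^b$, where $b\ge0$. Then a finite sequence of moves and restrictions leads to a level holding this list. The sequence does not depend on $U$. Each restriction sets some bits equal to zero, and only the old sheet $0$ survives.
\end{lem}

\begin{proof}
Moves with trivial $\pi_\kappa$, restricted to $s=0$, allow us to replace $g_1,\dots,g_5$ by any words in them, using the other five registers as workspace. Another move makes $g_1,\dots,g_4$ act only where $s=0$, and makes $g_5$ exchange the values of $s$. This turns a four-generated group into its wreath product with $\Z/2$.

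First let $b\le1$. Put $\B=\langle g_1,g_2\rangle$ if $b=0$, and $\B=\langle g_1,g_2\rangle\wr\Z/2$ if $b=1$. The group $\B\wr\Z/2^{i+1}$ is four-generated and lies in $(\B\wr\Z/2^i)\wr\Z/2$. So we can reach generators of $\B\wr\Z/A'$, where $A'$ is the length of the new list. Every member of the list is induced on the old sheet $0$ by an element of $\B$. Hence the required $g_1,g_2$ are induced by words in these generators. Substitute them and restrict to the old sheet $0$. For larger $b$, repeat the process.
\end{proof}

Fix a horizontal letter $e$ of kind $g_2$. Let $\ell$ be a common multiple of the lengths of the simple closed paths over $e$ in $\Theta_0$, and let $z>1$ be odd and prime to $\ell$. Let $\A$ be the finitely generated group of maps
\[
(u,w)\mapsto(Tu+B,\ z^iw+b),\qquad T\in\rho(R),\ B\in M_N(\Z),\ i\in\Z,\ b\in\Z[1/z].
\]
It acts on $M_N(\Z/2^k)\times\Z/4\ell2^n$ for all $k,n$. Fix a generating list of length a power of two, beginning with $w\mapsto w+1$. Let $a_W\in\A$ be the map $u\mapsto T_Wu+(T_W-I)/2$, which multiplies $I+2u$ by $T_W$.

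Write $u'=s+2u$, with $s$ a matrix of bits. Since $T\equiv I$ modulo $2$, the action of $\A$ on $u'$ is given by a homomorphism $\A\to\A\wr(\Z/2)^{N^2}$, independent of $k$. The same holds for $w'=s+2w$, with a single bit.

By \cite{Min}, there is a machine with five counters $\nu_1,\dots,\nu_5$, initially zero, which behaves as follows. In its waiting state, it either increments $\nu_1$ and waits again, or starts a deterministic computation. This computation never changes $\nu_1$ and halts exactly when $\nu_1\in S$. Each instruction changes counters by at most one. The runs form a tree, in which distinct nodes of the same depth have distinct configurations.

To each non-halting node of depth $i$ we attach an \textit{epoch} of size $n=n_0+i$. It consists of \textit{main levels} joined by \textit{programs}, which are fixed finite sequences of moves. Each main level has index $0$ and holds our generating list, acting on pairs $(u,w)$ with $w\in\Z/4\ell2^n$. Idle moves are inserted to make the length of each program divisible by $\tau$.

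Every program begins by \textit{gathering}. For each $a$ in a finite subset of $\A$, specified below, it puts in $g_1$ an element acting as $a$ on sheet $0$, and then restores $g_1$ from a copy. In this way the color at $(u,w)a$ enters the data. An epoch has three phases.

\smallskip
\textit{Growth.} For $k=0,\dots,n-1$, the main level has $u\in M_N(\Z/2^k)$, represented by entries in $[0,2^k)$. The program replaces $u$ by $s+2u$, using Lemma \ref{lem:hold}.

\smallskip
\textit{Comparison.} Now $u\in M_N(\Z/2^n)$. There are $2^n$ \textit{rounds}, numbered $r=0,\dots,2^n-1$. Each consists of $n$ programs, numbered $k=0,\dots,n-1$. The program gathers and then holds the same list again, by Lemma \ref{lem:hold} with $b=0$. The passage from one base vertex to the next is a bijection. We may therefore repeat these moves a fixed number of times, so that the whole program returns every base vertex to itself.

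\smallskip
\textit{Switch.} Use Lemma \ref{lem:hold} to hold a list of length $2^\tau$ acting on triples $(u,w',i)$. Here $w'=s+2w$, and $i$ is to be the sheet of the next main level. Members $0$ and $1$ of the list are the registers $g_1,g_2$ of that main level, acting on $(w',i)$. The member at the address of $W$ is $a_W$.

Copy $g_2$ to every $p_W$. For $j=0,\dots,\tau-1$, put $g_1^{2^j}$ in $g_3$, wait until the next level has index $j$, and apply the move $p\mapsto g_3^\beta pg_3^{-\beta}$. Now $p_W$ acts on sheet $0$ as $a_W$. Next, make $g_1,g_2$ act on sheet $0$ as members $0$ and $1$. Finally, apply the move with trivial permutations and
\[
\omega(g_1)=pg_1,\qquad\omega(g_2)=pg_2,\qquad\omega(\kappa)=p\ \text{ for all other kinds}.
\]
Restrict to sheet $0$ and to the invariant set $x\equiv I+2u \pmod{2^n}$. An edge with wall $W$ multiplies $x'=I+2u\in P_{n+1}$ by $T_W$. So the result consists of two copies, one for each value of the last bit, of a main level of size $n+1$ with position $x'$ and $k=0$.

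The machine now executes one instruction. We keep the copy with last bit $0$. If the machine is waiting, we also keep the other copy, for the node which starts the computation. The first main level of a halting node is called \textit{final}, and has nothing above it.

\smallskip
Let $Y$ be the union of all levels and layers. The levels form a tree. Those belonging to the computation with $\nu_1=\nu$ form the \textit{branch} $\nu$. The map $Y\to\X$ is an immersion.

In each level, let $A$ be the vertex with $\theta=\theta^*$, $x=I$, and $u$, $w$, the sheet and the bits of the current program all zero. Let $B$ differ from it only in having $w=2\ell2^n$. In the first level of an epoch, the path over $e$ starting at $A$ has $w=i$ at its $i$th vertex. Since $T^{2^n}\equiv I \pmod{2^n}$ for $T\in\rho(R)$, it reaches $B$ after $2\ell2^n$ edges and closes up after $4\ell2^n$. We call it the \textit{$e$-cycle}.

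\subsection{Colors}
The constants are chosen in the following order: an integer $M$ depending only on the skeleton, fixed in Section 6; the programs; a large integer $K$; and a large $n_0$.

Put $c=2^k$ and $c_i=2^{\lfloor in/M\rfloor}$ for $0\le i<M$. We take $r=0$ outside the comparison phase, and $k=0$ during the switch.

If $Q$ is the product of the matrices $T^*$ of a program, from bottom to top, then position $xQ$ inherits from position $x$. After the growth phase, put $x^\flat=xQ^\flat$, where $Q^\flat$ is the product of the $T^*$ from the present level to the top of the switch. During growth, put $x^\flat=0$. Thus $x^\flat$ is unchanged by inheritance during the comparison phase and the switch, and it is the position tested at the end of the switch. All $n2^n$ comparison programs of an epoch have the same $Q$. So at the start of the first round, $Q^\flat$ is congruent modulo $2^n$ to the matrix $Q$ of the switch alone.

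The \textit{variables} are $c,r,\nu_1,\dots,\nu_5$ and the entries of $x,x^\flat,u$. Inside a program, the color of a vertex is its datum, together with $\theta^*$ and the place reached in the program. At a main level the color has the following parts.
\begin{enumerate}
\item[(C1)] The \textit{control}: the next program, whether $k=n-1$, the vertex $\theta^*$, the residue of $n$ modulo $M$, the state of the machine and, before a switch, which counters vanish.
\item[(C2)] The sheet, and $\eta=\lfloor w/2^n\rfloor\in[0,4\ell)$. During growth, also $\min(k,K)$ and that many leading binary digits of the entries of $u$.
\item[(C3)] The \textit{record}. For every monomial $\xi$ of degree at most $4$ in the variables, every $i$, and $\epsilon\in\{0,1\}$, it has an entry in $\frac1K\Z/\Z$ within $1/K$ of $c_i\xi w^\epsilon/2^n$. On a given level, this entry depends only on $w$ modulo $2^n$ and on the rows of $x$ (or $x^\flat$) and $u$ occurring in $\xi$.
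\item[(C4)] Whether $u=0$, whether $w=0$, and the flags and marks defined in the next proof.
\end{enumerate}

\begin{lem}\label{lem:colors}
The colors can be defined so that \textup{(R1)--(R3)} hold. In a final level, they determine which edges lie on the $e$-cycle.
\end{lem}

\begin{proof}
On the lowest level, we obtain the record by rounding. We must show that the color at the top of a program is determined by its bits and the gathered colors. This is clear for (C2), and for the conditions $u=0$ and $w=0$. Note that vertical edges preserve $\eta$.

\textit{The record.} Let $z'=z^{2^h}$. We gather at the points $w+1$, $z'w$ and $z'(w+1)$. If $K>10z'$, approximations within $1/K$ to $\alpha$ and $z'\alpha$ in $\mathbb R/\Z$ determine $\alpha$ within $1/(z'K)$. Apply this to $c_i\xi w/2^n$ and $c_i\xi(w+1)/2^n$, and subtract. We learn all the quantities in (C3) within $2/(z'K)$.

In a growth or comparison program, the new variables are affine functions of the old ones, and these functions respect rows. They have the forms
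\[
x\mapsto xQ,\quad u\mapsto s+2u,\quad c\mapsto2c\text{ or }1,\quad r\mapsto r+1,
\]
together with the initialization of $x^\flat$ described above. So each new quantity is an integer combination of old ones.

At the switch, the new position is $I+2u$ and the new $w$ is $s+2w$. The counters change by at most one, each $c_i$ is multiplied by $1$ or $2$, and the other variables are reset. Each new quantity is then an integer combination of old ones involving only $u$, $w$ and the counters, plus a term $O(n^42^{-n/M})$. This term is less than $1/(4K)$ if $n_0$ is large.

By repeated squaring, the programs have length $O(h)$. So the absolute values of the coefficients in any of these combinations have sum at most $C^h$, for a constant $C$. Fix $h$ with $z'>10C^h$. Evaluate the combinations on our improved approximations and round. The error is at most $(\frac15+\frac14+\frac12)/K<1/K$. The required dependence on rows and on $w$ is preserved. The new record also shows whether $k=n-1$, since this means $c/2^n=1/2$.

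\textit{Flags.} There is a flag for each of $r+1$, the counters, and the entries of $x^\flat-I-2u$. The flag of $\xi$ is raised at the start of each round. It is lowered if the approximation to $c\xi/2^n$ given by the record is more than $1/4$ from zero. If $\xi\not\equiv0\pmod{2^n}$, then $2^k\xi/2^n=1/2$ for some $k<n$. So at the end of a round the flag is up exactly when $\xi\equiv0$. These flags detect the last round and the vanishing counters. They also define the restriction at the end of the switch. Each depends on at most one row of $x$.

\textit{Marks.} Let $I+2u_i$ be the position of the $i$th vertex of the $e$-cycle at the top of the switch, and put $w_i=\lfloor i/2\rfloor$. The pair $(u_{i+1},w_{i+1})$ is obtained from $(u_i,w_i)$ by an element of $\A$ depending only on $\theta^*$ and on $i$ modulo $2\ell$. We gather the inverses of all these elements.

There is one mark for each residue modulo $2\ell$. After $j$ comparison programs, it records whether $(u,w)=(u_i,w_i)$ for some $i\le j$ with that residue. Initially this is the test $u=0$, $w=0$, and each program updates it from the gathered marks. Since $n2^n\ge8\ell2^n$, the whole cycle is marked before the switch. A final level keeps the marks and the last binary digit of $w$ in its color. These identify the cycle.
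\end{proof}

\subsection{Labels}
The \textit{public part} of a color consists of the place in the current program, the bits created by that program, and (C1)--(C3) as inherited from the last main level, except that $\eta$ is given only modulo $2\ell$.

An \textit{ordinary} edge of $Y$ is labelled by its image in $\X$ and the colors of its ends. There are two exceptions.
\begin{itemize}
\item In a layer between two levels of a branch, the edges over the first letter of a chain $(\mu,0)$ are \textit{rail edges}. Their labels give their images in $\X$ and only the public parts of the colors of their ends.
\item In a final level, the \textit{arc} is the part of the $e$-cycle from $A$ to $B$. Its edges are oriented towards its midpoint and are all labelled by one new letter $b$.
\end{itemize}
The rail edges form disjoint vertical lines. In each branch, the vertices $A$ form one such line and the vertices $B$ form another, because $T^*IT^*=I$ and every restriction retains them. We call these two lines the \textit{rails}. By (C3), they have the same labels.

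If the lowest level is disconnected, join its components by finitely many \textit{bridges}, each labelled by its own new letter. Let $G$ be the group generated by the labels, with the boundary labels of the cells of $Y$ as relators. The presentation is finite by (R1).

\begin{prop}\label{prop:window}
The label of a window determines the label of its cell and its place on that cell. Any path in $Y$ with the same label is the corresponding window of a cell with the same label. Consequently, all pieces are shorter than $L/40$.
\end{prop}

\begin{proof}
Two consecutive edges determine the cell of $\X$ and the place on it. For a vertex $v$ of the cell in $Y$, let $x_v$ be its position if it is on the floor, and its position times $T^*$ otherwise. At the top of a switch we reduce modulo $2^n$.

Along an edge of the cell with wall $W$, the matrix $x_v$ is multiplied on the left by $T_W$. These matrices commute, and each changes only its own rows. Thus the rows of $x_v$ belonging to $W$ depend only on the $W$-coordinate of $v$ in the cube, and are constant if $W$ does not pass through the cube. The $U$-coordinates along the floor are $\upsilon a$, with $\upsilon$ fixed and $a\in\mathcal T$.

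Take any $v$, any $a\in\mathcal T$, and one component of $\operatorname{col}(x_v,\upsilon a)$. By (R3) it depends on at most four walls, so some block contains none of them. By \eqref{eq:rot} and Lemma \ref{lem:floors}(2), the window contains a vertex with the same relevant rows and with $U$-coordinate $\upsilon a$. That vertex displays the component. Hence the window determines the colors on the floor and the data at the top. By (R2), it determines the whole label.

Now take another path with the same label. Its level is followed by the same move, by (R1). The floor lifts along the path, and the argument above gives the same data at the top. So the cell is retained, with the same label.

Finally, a subword of length $L/40$ of a relator contains the label of a window. Relators have distinct letters, and so are not proper powers.
\end{proof}

\begin{lem}\label{lem:embed}
The complex $Y$ is homotopy equivalent to a finite graph. A path in $Y$ which avoids the bridges, and whose image in $\X$ is a null-homotopic loop, is itself a null-homotopic loop.
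\end{lem}

\begin{proof}
Each horizontal edge at the top of a layer lies in exactly one cell of that layer. Collapse these cells, and then collapse the chains of vertical edges. Each layer thus retracts to the level below it, which proves the first assertion.

For the second, use Proposition \ref{prop:skeleton}(2). If the path is not horizontal, Britton's lemma gives a subpath $t\gamma t'$ whose image can be pushed across an edge space, where $t,t'$ are vertical and $\gamma$ is horizontal. The vertex and edge spaces of $Y$ cover those of $\X$, and $Y\to\X$ is an immersion. So this homotopy lifts to $Y$. Induction reduces us to a horizontal path, where the claim is clear.
\end{proof}

\section{Paths with the same label}

The \textit{message} of a vertex of size $n$ is
\[
\m=2^{-n}(1,c,r,\nu_1,\dots,\nu_5,w,x,u,0,\dots,0)\in(\mathbb R/\Z)^D.
\]
Inside a program, $x$ is the current position and the other entries are those of the last main level. A vertex is determined by its image in $\X$, its color and its message.

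\begin{lem}\label{lem:transport}
For every oriented edge from $v$ to $v'$, other than a bridge, and every $i$, there are a positive integer $a$ and an integer matrix $\Lambda$ such that
\[
a\,(c_i\m)(v')=\Lambda\,(c_i\m)(v).
\]
They are determined by the image of the edge in $\X$ and the public parts at its ends. They are bounded independently of $K$.
\end{lem}

\begin{proof}
The position changes by $x\mapsto T_Wx$ or $x\mapsto T_WxT^*$. Along a horizontal edge, $(u,w)$ changes by one of finitely many elements of $\A$, determined by the public part and the wall. A power of $z$ clears the denominators. During growth, the new $u$ is $Tu+B-cB'$ for a bounded integer matrix $B'$. For large $K$, this carry is determined by the leading digits at the two ends.

Along a vertical edge, the remaining entries change only at the top of a program. They do so by the affine substitutions in the proof of Lemma \ref{lem:colors}, which can be inverted after multiplication by $2$. When $c$ is reset at the end of growth or of a round, use $2c/2^n=0$. At the switch, the old $x,u,w$ are recovered from the new position $I+2u$ and from $s+2w$.
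\end{proof}

By a \textit{pair} we mean two distinct paths $\gamma,\gamma'$ in $Y$ with the same label, containing an ordinary edge but no bridge or $b$-edge. Primes refer to the second path. The labels show the switches, so $n-n'$ is constant along a pair.

At each time, the records show that
\[
c_i\m-c_i'\m'\qquad\text{and}\qquad x^{\otimes3}\otimes c_i\m-x'^{\otimes3}\otimes c_i'\m'
\]
have real lifts $\delta$ and $\Delta$ with entries $O(1/K)$. Inside a program we use here that the position differs from the inherited one by a bounded matrix. For a covector $\lambda\in\mathbb Q^D$, write $\Delta(\lambda)$ for the $N^3\times N^3$ matrix obtained by contraction.

Lemma \ref{lem:transport} gives linear relations modulo $1$ between these quantities at consecutive times. Both sides of each relation are killed by the smaller of the two moduli, so the relation can be multiplied by $x^{\otimes3}$. We fix $K$ so large that all terms in the lifted relations are less than $1/2$. The relations then hold exactly for the lifts. Writing $0$ and $1$ for the two ends of the pair, we obtain
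\begin{equation}\label{eq:lift}
\delta_1=\Lambda\delta_0,\qquad \Delta_1(\lambda)=\rho(\gamma)^{\otimes3}\,\Delta_0(\lambda\Lambda)\,Q^{\otimes3}.
\end{equation}
Here $\Lambda$ is a rational matrix, and $Q$ is the product of the $T^*$ of the layers crossed. Since the levels form a tree, $Q$ depends only on the first and last levels of $\gamma$.

In particular, $\m\ne\m'$ at all times. Otherwise $\delta$, for $i=0$, would vanish at all times, and the two paths would coincide at an ordinary edge and hence everywhere.

\begin{lem}\label{lem:round}
A path in a pair cannot visit levels both below and above a round. Hence its sizes differ by at most one, and it meets at most one branch.
\end{lem}

\begin{proof}
Suppose it does. The labels count the programs in the round, so $n=n'$ and $k=k'$ there. Take a subpath running from $k=0$ to $k=n-1$ within the round. Along it, $\m-\m'$ is transformed by automorphisms, so it has constant order $2^h>1$. At the main level with $k=h-1$, some coordinate of $c(\m-\m')$ equals $1/2$. This contradicts the equality of the records. The last assertion follows because a path violating it would cross a whole epoch.
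\end{proof}

\begin{lem}\label{lem:rail}
Suppose that both paths of a pair start at position $I$. If their sizes at the end are $n\ge n'$, then $\|\rho(\gamma)Q\|\le2^{n/3}$.
\end{lem}

\begin{proof}
Take $i=0$. Then $\Delta_0=I\otimes\delta_0$, so $\Delta_1=(\rho(\gamma)Q)^{\otimes3}\otimes\delta_1$ by \eqref{eq:lift}. Some entry of $\delta_1$ has absolute value at least $2^{-n}$, while all entries of $\Delta_1$ are less than $1$.
\end{proof}

\begin{lem}\label{lem:level}
There is a constant $C_0$, depending only on the skeleton, with the following property. If the first path of a pair begins and ends in one level, of size $n\ge n'$, then
\[
|\gamma|\le C_0\lceil n/M\rceil.
\]
\end{lem}

\begin{proof}
Here $Q=I$. Put $E=\lceil n/M\rceil$. We first choose $i$ and an integer covector $\lambda$ such that $2^E\Delta_0$ and $2^E\Delta_1$ are integral and, at the terminal end,
\begin{equation}\label{eq:lambda}
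\lambda(c_i'\m')=0\ne\lambda(c_i\m).
\end{equation}

If $n>n'$, take $i=M-1$. Then $c_i\m$ has order $2^E$. Since $n\equiv n'\pmod M$, the vector $c_i'\m'$ has smaller order. A suitable multiple of the first coordinate serves as $\lambda$.

If $n=n'$, let $2^h$ be the larger of the orders of $\m-\m'$ at the two ends. Reversing the paths if necessary, we assume it is attained at the terminal end. Take the largest $i$ with $c_i<2^h$. At both ends $x\equiv x'\pmod{2^{n-h}}$, so $2^h$ kills $x^{\otimes3}\otimes\m-x'^{\otimes3}\otimes\m'$. As $2^h/c_i\le2^E$, integrality follows. Choose a coordinate in which $c_i\m$ and $c_i\m'$ differ. Subtracting a suitable integer multiple of the first coordinate gives $\lambda$.

By \eqref{eq:lambda}, $\Delta_1(\lambda)\equiv\lambda(c_i\m)x^{\otimes3}$ modulo $1$. Multiplying by the order of $\lambda(c_i\m)$ gives an integer matrix congruent to $I$ modulo $2$. So $\det\Delta_1(\cdot)$ is a nonzero polynomial of degree $N^3$. We may therefore replace $\lambda$ by an integer covector with entries in $[0,N^3]$ for which $\Delta_1(\lambda)$ is invertible. By \eqref{eq:lift},
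\[
(\rho(\gamma)^{-1})^{\otimes3}=\Delta_0(\lambda\Lambda)\,\Delta_1(\lambda)^{-1}.
\]
This lies in the span of the $D$ matrices $\Delta_0(\lambda_j)\operatorname{adj}\Delta_1(\lambda)$, where the $\lambda_j$ are the coordinate covectors. After clearing denominators, their norms are at most $2^{CE}$, with $C$ depending only on $N$. Now apply Lemma \ref{lem:rho}(2).
\end{proof}

\section{Malnormality and the membership problem}

We can now fix $M$. Choose it so that, for all large $n$,
\begin{equation}\label{eq:M}
|g|\le C_0\lceil n/M\rceil+2\ell\quad\Longrightarrow\quad\|\rho(g)\|\le2^{n/3}.
\end{equation}
This choice depends only on the skeleton.

For each $\nu\in S$, the branch $\nu$ has a final level. Let $\mathcal L_\nu$ be the embedded path which goes up the rail of $A$, along the arc, and down the rail of $B$. Its label has the form $\alpha\alpha^{-1}$. Fold each $\mathcal L_\nu$ in half, and call the quotient $\overline Y$. The image of the two rails is called a \textit{seam}. The paths $\mathcal L_\nu$ are disjoint and their images are segments, so $Y\to\overline Y$ is a homotopy equivalence.

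The two preimages of a vertex of a seam have the same public part and different $\eta$. The two preimages of any other folded vertex have $\eta<\ell$ and $\ell\le\eta<2\ell$ respectively, so they have different public parts. It follows that $\overline Y$ satisfies Lemma \ref{lem:sc}(a). It also follows that a path labelled by a window lifts to $Y$. So condition (b) holds by Proposition \ref{prop:window}.

\begin{prop}\label{prop:malnormal}
Essential closed paths in $\overline Y$ with the same label have the same initial vertex.
\end{prop}

\begin{proof}
Suppose that $\gamma,\gamma'$ are a counterexample. We may assume that their label is cyclically reduced and that $n\ge n'$. The paths are at different vertices at all times, so they avoid the bridges. The rail edges and $b$-edges form a forest, so the label contains an ordinary letter.

We cut the cyclic label in three ways. First, remove each maximal run of letters $b^{\pm1}$. Second, cut between consecutive letters which give different public parts for their common vertex. At these two kinds of cut, both paths are on a folded arc. Third, suppose that two ordinary letters are separated by an uncut, possibly empty, run of rail letters, and that they give different values of $\eta$ at its ends. Then cut at the start of the run. Since vertical edges preserve $\eta$, both paths are there on a seam.

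By the description of preimages above, the resulting subpaths lift to $Y$. Each contains an ordinary edge, since a reduced path of rail edges cannot leave a final level and return to it. Thus corresponding subpaths of $\gamma$ and $\gamma'$ form pairs.

If there are no cuts, we have a pair of closed paths. Applying Lemma \ref{lem:level} to their powers shows that the image of $\gamma$ in $R$ has finite order. By Proposition \ref{prop:skeleton}(1) and Lemma \ref{lem:embed}, $\gamma$ is null-homotopic, a contradiction.

Otherwise, let $\sigma$ be one of the lifted subpaths of $\gamma$. By Lemma \ref{lem:round}, both its ends lie on the same $\mathcal L_\nu$. We claim that $\sigma$ is homotopic, relative to its ends, into $\mathcal L_\nu$. This will finish the proof, since $\gamma$ is then homotopic into a segment.

If one end of $\sigma$ is at a cut of the third kind, we take it to be the initial end. Let $n$ be the size at the terminal end. The positions at the two ends satisfy
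\begin{equation}\label{eq:pos}
x_1\equiv\rho(\sigma)x_0Q\pmod{2^{n-1}}.
\end{equation}
Moreover $Q=\rho(\sigma_0)^{-1}$, where $\sigma_0$ runs along a rail from the first level of $\sigma$ to its last level.

Suppose first that both ends are at cuts of the third kind. Then $\rho(\sigma)Q\equiv I$ by \eqref{eq:pos}, and Lemma \ref{lem:rail} forces $\rho(\sigma)Q=I$. So $\sigma$ and $\sigma_0$ have homotopic images in $\X$. Take $\sigma_0$ on the rail where $\sigma$ starts. By Lemma \ref{lem:embed}, the two paths are homotopic in $Y$.

Now suppose that the terminal end is on the arc. Let $\gamma_0$ be the simple closed path over $e$ at the base vertex $\theta^*$ of the final level. Complete the image of $\sigma$ to a loop $\hat\sigma$ at $\theta^*$ as follows. Join the terminal end to $\theta^*$ by fewer than $\ell$ edges of $\gamma_0$. Do the same at the initial end, unless it is at a cut of the third kind, in which case use the rail.

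By \eqref{eq:pos}, $\rho(\hat\sigma)$ is congruent modulo $2^{n-1}$ to a power of $\rho(\gamma_0)$. Its norm is $O(2^{n/3})$. This follows from Lemma \ref{lem:rail} if we used the rail, and from Lemma \ref{lem:level} and \eqref{eq:M} otherwise. Hence the integer matrix
\[
\rho(\hat\sigma)\rho(\gamma_0)-\rho(\gamma_0)\rho(\hat\sigma)
\]
is divisible by $2^{n-1}$ and has smaller norm, so it vanishes. By Proposition \ref{prop:skeleton}, $\hat\sigma$ is homotopic to $\gamma_0^a$ for some $a$. Cyclic subgroups of $R$ are undistorted, so Lemma \ref{lem:rho}(1) gives $|a|=O(n)$.

By Lemma \ref{lem:embed}, $\sigma$ is homotopic to a path which goes up the rail, if necessary, and then follows the $e$-cycle for $O(n)$ edges. The latter part has both ends on the arc, and the rest of the cycle has $2\ell2^n$ edges. So this part stays in the arc. The claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
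By Proposition \ref{prop:window}, $G$ is a torsion-free $C'(1/6)$ group. Fix a vertex $o$ in the lowest level. By Lemma \ref{lem:sc} and Proposition \ref{prop:malnormal}, $H=\pi_1(\overline Y,o)$ is a malnormal subgroup of $G$. It is free of finite rank by Lemma \ref{lem:embed}.

Given $\nu$, we can compute the finite part of $Y$ up to the first level of the branch $\nu$. Let $\alpha_\nu,\beta_\nu$ be the labels of paths in this part from $o$ to the vertices $A$ and $B$ of that level. Put $h_\nu=\alpha_\nu\beta_\nu^{-1}$. By the first assertion of Lemma \ref{lem:sc}, $h_\nu\in H$ exactly when these two vertices coincide in $\overline Y$. This happens exactly when $\nu\in S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:distortion}]
Take $S$ non-recursive. The group $G$ is hyperbolic, and is virtually special by \cite{Wi1,Ag}. Its word problem is solvable, so a recursive bound on the distortion of $H$ would decide membership in $H$. Quasiconvex subgroups are undistorted.
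\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:double}]
With $S$ non-recursive, consider the double $G*_HG$. The presentation complex of $G$ is aspherical and $H$ is free of finite rank. So the double has a finite two-dimensional classifying space. The two copies of $h_\nu$ are equal in it exactly when $h_\nu\in H$. Hence its word problem is unsolvable.

By malnormality, a nontrivial element fixes at most one edge of the Bass-Serre tree. Suppose that $a,t$ generate a Baumslag-Solitar subgroup, with $ta^it^{-1}=a^j$. If $a$ is hyperbolic on the tree, then $\langle a,t\rangle$ acts faithfully on its axis and is virtually cyclic, which is impossible. If $a$ is elliptic, the points fixed by nontrivial powers of $a$ form a vertex or an edge, invariant under $t$. Then $\langle a,t\rangle$ is conjugate into a copy of the hyperbolic group $G$, which is again impossible.
\end{proof}

\end{document}
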